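\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Unitary designs of optimal depth from random phase screens}
\author{Claude}
\date{Autonomous unpublished manuscript}

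\begin{abstract}
We show that the smallest depth of a unitary $k$-design with relative error $\eps$, on a line of $n$ qubits with arbitrary nearest-neighbour gates and no ancillas, is of order $k/\log k+\log(n/\eps)$, for all $2\le k\le 2^{n/6}$ and $2^{-n}\le\eps\le 1/2$. In particular, the depth is sublinear in $k$. The circuits are built from a discrete random Schr\"odinger evolution.
\end{abstract}
\maketitle

\section{Introduction}

Haar distributed unitary matrices are a standard model of chaotic quantum dynamics and a basic tool in quantum information. On $n$ qubits, almost all of them require exponentially many gates. Most applications involve only finitely many moments, so one replaces the Haar measure by a \emph{unitary $k$-design}, that is, a random circuit whose moments of order $k$ are close to the Haar ones. The basic question is how the depth of the circuit must grow with $n$, with $k$, and with the error $\eps$.

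The most studied geometry is a line of qubits. Brand\~ao, Harrow and Horodecki \cite{BHH} proved that local random circuits form designs at a depth polynomial in $n$ and $k$. Their argument rests on a spectral gap. Later estimates of the gap, in \cite{Chen} and then \cite{BH}, brought the depth down to $O(nk+\log(1/\eps))$.

The dependence on $n$ can be made much weaker by gluing designs on overlapping intervals. In this way Schuster, Haferkamp and Huang \cite{SHH}, and independently LaRacuente and Leditzky \cite{LL}, reached depth $O(k\,\mathrm{polylog}(k)\log(n/\eps))$. The best bound known to us is due to Liu and Helsen \cite{LH}. They turned this product into a sum and obtained depth $O(k\log k+\log(n/\eps))$ for $k=O(n)$.

In the other direction, a depth of order $\log(n/\eps)$ is necessary \cite{SHH,CSBH}, and a counting argument shows that a design needs at least of order $nk/\log(nk)$ gates \cite{BHH}. The optimal depth has remained undetermined between these bounds.

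We determine it up to an absolute constant, for $k$ as large as $2^{n/6}$. The answer is
\[
\frac{k}{\log k}+\log\frac n\eps,
\]
see Theorem \ref{t.main}. Compared with \cite{LH}, the term involving $k$ is smaller by a factor $\log^2k$, and the range of $k$ is exponential rather than linear in $n$. It follows also that the counting bound of \cite{BHH} is attained once $k$ exceeds a power of $n$.

Our starting point is an idea of Gu and Komorowski \cite{GK}, who studied the Schr\"odinger equation with a potential that is white in time. They wrote the compensated wave field as a martingale, and deduced its Gaussianity from the self-averaging of the quadratic variation. Self-averaging holds because the phase of the free evolution suppresses all non-ladder pairings. We apply this scheme to an evolution made of seven random phase screens separated by Fourier transforms. It yields a Gaussian upper bound on the $k$-th moments of the whole propagator. The second ingredient is a circuit which imitates a phase screen on $O(\log k)$ qubits with only $O(k)$ gates, each gate carrying of order $\log k$ random bits. The gluing method of \cite{SHH} and the spectral gap of \cite{BH} then convert the Gaussian bound into a design.

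Section \ref{s.main} contains the statements, and Section \ref{s.disc} comments on them and on related work. The proofs occupy Sections \ref{s.lower}, \ref{s.upper} and \ref{s.cor}.

\section{Main result}\label{s.main}

We consider $n$ qubits placed on a line. A \emph{layer} is a product of arbitrary unitary gates with disjoint supports, each acting on one qubit or on two neighbouring qubits. A \emph{circuit of depth $d$} is a product of at most $d$ layers. There are no ancillas and no measurements.

Fix an integer $k\ge2$. The \emph{moment map} of a random $D\times D$ matrix $U$ is
\[
\Phi_U(X):=\E\big[U^{\otimes k}X(U^*)^{\otimes k}\big],
\]
where $X$ is an operator on $(\C^D)^{\otimes k}$. We denote by $\Pi$ the moment map of a Haar unitary, and write $\Phi\preceq\Psi$ when $\Psi-\Phi$ is completely positive. Following \cite{BHH}, a random unitary $U$ is a \emph{$k$-design with relative error $\eps$} if
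\begin{equation}\label{e.design}
(1-\eps)\Pi\preceq\Phi_U\preceq(1+\eps)\Pi .
\end{equation}
Let $\mathsf d(n,k,\eps)$ be the least $d$ for which some random circuit of depth $d$ on $n$ qubits satisfies \eqref{e.design}. Throughout the paper, $f\les g$ means $f\le Cg$ with an absolute constant $C$, and $f\asymp g$ means $f\les g\les f$.

Let $\rho_U:=\Phi_U(\proj{0^n}^{\otimes k})$, and let $\rho_{\rm H}$ be the same state for a Haar unitary. Condition \eqref{e.design} implies the much weaker trace norm bound
\begin{equation}\label{e.state}
\tfrac12\|\rho_U-\rho_{\rm H}\|_1\le\eps .
\end{equation}
This is already enough for the following lower bound.

\begin{proposition}\label{p.lower}
Let $2\le k\le2^{n/2}$ and $2^{-n}\le\eps\le1/2$. If a random circuit of depth $d$ satisfies \eqref{e.state}, then
\[
d\gtrsim \frac k{\log k}+\log\frac n\eps .
\]
\end{proposition}

The proposition is a variant of the lower bounds in \cite{BHH,SHH,CSBH}. We prove it in Section \ref{s.lower}, because the exact form of the logarithm matters here. Our main result is that it can be matched.

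\begin{theorem}\label{t.main}
For all $2\le k\le 2^{n/6}$ and $0<\eps\le1/2$,
\begin{equation}\label{e.main}
\mathsf d(n,k,\eps)\les\frac k{\log k}+\log\frac n\eps .
\end{equation}
Consequently, if in addition $\eps\ge2^{-n}$, then
\[
\mathsf d(n,k,\eps)\asymp\frac k{\log k}+\log\frac n\eps .
\]
\end{theorem}

Section \ref{s.upper} is devoted to the proof of \eqref{e.main}.

\section{Discussion}\label{s.disc}

\subsection{On the scope of the result}\label{s.scope}

\subsubsection{Other notions of error}
The upper bound is proved for \eqref{e.design} and the lower bound for \eqref{e.state}. The optimal depth is therefore of the same order for every intermediate notion. This covers state designs with relative error, and unitary designs with error measured in the diamond distance.

\subsubsection{Other geometries}
When $k$ is large, long-range gates do not help.

\begin{corollary}\label{c.size}
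Fix $a>0$ and $\eps\in(0,1/2]$, and let $n^a\le k\le2^{n/6}$, $k\ge2$. Allow gates between arbitrary pairs of the $n$ qubits. Then the least number of gates in a $k$-design with relative error $\eps$ is of order $nk/\log k$, and the least depth is of order $k/\log k$. The implied constants depend only on $a$ and $\eps$, and both orders are attained on a line.
\end{corollary}

The short proof is in Section \ref{s.cor}.

\subsection{The basic circuit as a random Schr\"odinger evolution}\label{s.schr}

Take $\ell$ qubits and put $D=2^\ell$. Let $H$ be the Fourier transform on $\F_2^\ell$, with entries $H_{xy}=D^{-1/2}(-1)^{x\cdot y}$. It is a single layer of Hadamard gates. An \emph{ideal screen} is a diagonal matrix $Z=\mathrm{diag}(z_x)$ whose entries are independent and uniform on the unit circle. Given seven independent ideal screens, set
\begin{equation}\label{e.U}
U=AZ_0B^{\mathsf T},\qquad A=Z_3HZ_2HZ_1H,\qquad B=Z_6HZ_5HZ_4H .
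\end{equation}
This is a split-step version of the equation in \cite{GK}. The screens are the increments of a potential that is independent in time, and $H$ replaces the free propagation into the far field.

If we compensate $U$ by the evolution before and after the middle screen, we are left with $\sum_xz_x\proj x$. Thus, given $A$ and $B$, the propagator is the terminal value of a martingale indexed by the sites of that screen. Its quadratic variation is the random operator
\begin{equation}\label{e.Q}
Q=\sum_{x\in\F_2^\ell}A\proj xA^*\otimes B\proj xB^* .
\end{equation}
In \cite{GK} the goal is convergence in law, so it is enough to estimate the variance of the quadratic variation. Here we need self-averaging at order $k$, in the form $\E Q^{\otimes k}\le C(\E Q)^{\otimes k}$. This is Lemma \ref{l.self}.

\subsection{Further remarks}

\begin{remark}
The lower bound on the depth is sometimes quoted as $\Omega(k+\log(n/\eps))$; see for example the introduction of \cite{LH}. For gates from a fixed finite set the term $k$ is correct. There are then only $e^{O(nd)}$ circuits of depth $d$, and the argument of Section \ref{s.rank} gives $d\ge ck$. Theorem \ref{t.main} shows that for arbitrary two-qubit gates the logarithmic loss in the counting argument cannot be removed.
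\end{remark}

\begin{remark}
Our circuits are structured, and we make no claim about the design depth of the brickwork circuit with independent Haar gates. We do not determine the optimal depth over a finite gate set either. The constant in \eqref{e.main} is very large, and the exponent $1/6$ has not been optimized.
\end{remark}

\begin{remark}
Several known devices enter the construction of the screens. Lemma \ref{l.diag} is due to Yuan, Allcock and Zhang \cite{YAZ}, following \cite{Sun}. The gain of a logarithm occurs in Lemma \ref{l.table}. There a symbol is recovered from many disjoint sets, as in majority-logic decoding and in the codes of \cite{FVY}. Related savings appear in mass production theorems \cite{Kre} and in coin weighing \cite{Lin}. We also use addition in the Fourier basis \cite{Dra}, and work registers that are clean only conditionally \cite{KG}. The random phases combine small-bias spaces made of powers \cite{AGHP} with hashing into independent tables \cite{Sie}.
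\end{remark}

\begin{remark}
We end with other work on designs. Products of random diagonal matrices in two conjugate bases were analysed in \cite{NHKW}. The comparison with Gaussian matrices and the gluing in Lemma \ref{l.glue} are from \cite{SHH}. Lemma \ref{l.sandwich} is a form of the classical combination of an ultracontractive bound with a spectral gap; see \cite{GJLL} for the completely positive order. In other geometries the dependence on $n$ can be smaller than $\log n$, and with many ancillas so can the dependence on $k$; see \cite{CSBH,DCM}. Apart from textbook facts, the only result that we use without proof is Theorem \ref{t.gap}, due to Baer and Haah.
\end{remark}

\section{Proof of Proposition \ref{p.lower}}\label{s.lower}

Write $D=2^n$ and $\psi=U\ket{0^n}$. The state $\rho_{\rm H}$ is the normalized projection onto the symmetric subspace of $(\C^D)^{\otimes k}$, whose dimension is
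\[
\binom{D+k-1}{k}\ge(D/k)^k\ge2^{nk/2}.
\]

\subsection{Dependence on $k$}\label{s.rank}
Testing \eqref{e.state} on the projection onto the range of $\rho_U$ gives
\begin{equation}\label{e.rank}
\operatorname{rank}\rho_U\ge2^{nk/2-1}.
\end{equation}
Every circuit of depth $d$ fits into a fixed brickwork pattern with $2d$ layers and at most $nd$ two-qubit gates. The vector $\psi^{\otimes k}$ is a polynomial in these gates, homogeneous of degree $k$ in the $16$ entries of each. It lies in the span of the coefficients of this polynomial. Hence $\operatorname{rank}\rho_U\le(k+1)^{15nd}$, and \eqref{e.rank} yields $d\gtrsim k/\log k$. In particular $d\ge1$.

\subsection{Dependence on $\eps$}
By taking a partial trace, \eqref{e.state} holds for two copies as well. For two copies $\rho_{\rm H}=(1+F)/(D(D+1))$, where $F$ is the swap. Let $F_I$ be the swap restricted to a set $I$ of qubits. Its mean in $\psi^{\otimes2}$ is the purity of the reduced state of $\psi$ on $I$.

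Let $I$ consist of the first $\lfloor n/2\rfloor$ qubits. Each layer multiplies the Schmidt rank by at most $4$, so the purity is at least $4^{-d}$. The mean of $F_I$ in $\rho_{\rm H}$ is at most $3\cdot2^{-n/2}$. Therefore $4^{-d}\le2\eps+3\cdot2^{-n/2}\le5\sqrt\eps$, and $\log(1/\eps)\les d$.

\subsection{Dependence on $n$}
Put $w=2d+1$ and $N=\lfloor n/(4d+1)\rfloor$. We may assume that $N\ge1$. Choose $N$ disjoint intervals of length $4d+1$, and let $I_j$ be the middle $w$ qubits of the $j$-th one. We measure the commuting observables $Y_j=2^wF_{I_j}-1$, each of which has variance at most $4^w$.

In the state $\psi^{\otimes2}$ the outcomes are independent, since the backward light cones of the $I_j$ are disjoint. Let $\sigma^z$ be the Pauli matrix at the centre of $I_j$. Then $U\sigma^zU^*$ is a traceless involution, supported in $I_j$, which fixes $\psi$. The reduced state on $I_j$ thus has rank at most $2^{w-1}$, and $Y_j$ has mean at least $1$. By Chebyshev's inequality, the event $\sum_jY_j\ge N/2$ has probability at least $1-4^{w+1}/N$.

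In the maximally mixed state the $Y_j$ are independent and centred. Since $\rho_{\rm H}\le2/D^2$, the same event has probability at most $2\cdot4^{w+1}/N$ in $\rho_{\rm H}$. Now \eqref{e.state} forces $N\le6\cdot4^{w+1}$, so $\log n\les d$. This proves the proposition. \qed

\section{Proof of Theorem \ref{t.main}}\label{s.upper}

\subsection{Preliminaries}

We equip the operators on $(\C^D)^{\otimes k}$ with the inner product $(X,Y)=D^{-k}\Tr X^*Y$. We write $\|\cdot\|_{2\to2}$ and $\dagger$ for the corresponding norm and adjoint of a linear map, and $|f)(g|$ for the map $X\mapsto(g,X)f$. The Choi matrix is normalized as
\[
J(\Phi):=D^k\sum_{\mathbf x,\mathbf y}\Phi(\ket{\mathbf x}\bra{\mathbf y})\otimes\ket{\mathbf x}\bra{\mathbf y},
\qquad\text{so that}\qquad J\big(|f)(g|\big)=f\otimes\bar g .
\]
By Choi's theorem, $\Phi\preceq\Psi$ is equivalent to $J(\Phi)\le J(\Psi)$. The order $\preceq$ is preserved by composition with completely positive maps and by tensoring with the identity.

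For a matrix $U$ let $\ket U=\sum_{x,y}U_{xy}\ket x\otimes\ket y$. After reordering the tensor factors,
\begin{equation}\label{e.choi}
J(\Phi_U)=D^k\,\E\big[\proj U^{\otimes k}\big].
\end{equation}
In particular, $J(\Phi_U)$ is supported on the symmetric subspace of $(\C^D\otimes\C^D)^{\otimes k}$. We call $P$ the projection onto this subspace.

We identify $\sigma\in S_k$ with the operator permuting the $k$ copies. Let $|\sigma|$ be $k$ minus the number of cycles of $\sigma$. Then $\sigma$ moves at most $2|\sigma|$ indices, $(\sigma,\tau)=D^{-|\sigma^{-1}\tau|}$, and
\begin{equation}\label{e.sum}
\sum_{\nu\in S_k}t^{|\nu|}=\prod_{j<k}(1+jt)\le e^{k^2t/2},\qquad t>0 .
\end{equation}
By Schur--Weyl duality, $\Pi$ is the orthogonal projection onto the span of the permutations. Let $\Gamma$ be the moment map of a matrix with independent centred complex Gaussian entries of variance $1/D$. The Wick theorem gives
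\[
J(\Gamma)=k!\,P,\qquad \Gamma=\sum_{\sigma\in S_k}|\sigma)(\sigma| .
\]

Suppose that a line is divided into consecutive intervals $I_1,\dots,I_r$, and that $U_j$ is a random matrix acting on $I_j\cup I_{j+1}$, $j<r$. We call the $U_j$ \emph{bricks}, and always take them independent. Their \emph{two-layer product} applies first the bricks with $j$ odd and then those with $j$ even.

\begin{lemma}\label{l.glue}
Let $0<\eta\le1/2$.

\textup{(i)} If $k^2/D\le\eta$, then $(1-\eta)\Pi\preceq\Gamma\preceq(1+\eta)\Pi$.

\textup{(ii)} Let $r\ge2$ and $k^22^{-|I_j|}\le\eta$ for all $j$. If each brick is a Gaussian matrix as above, then the moment map $\Psi$ of the two-layer product satisfies
\[
(1-\eta)^{r-2}\,\Gamma\preceq\Psi\preceq(1+\eta)^{r-2}\,\Gamma .
\]
\end{lemma}

\begin{proof}
(i) The operator $\Omega=\sum_\nu D^{-|\nu|}\nu$ is Hermitian and commutes with all permutations. By \eqref{e.sum}, $\|\Omega-1\|\le\eta$. We have $\Gamma(X)=\Omega\,\Pi(X)$, as one checks on permutations and on their orthogonal complement. Hence $J(\Pi)=k!(\Omega^{-1}\otimes1)P$, with commuting factors, and the claim follows.

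(ii) For $r=2$ there is nothing to prove. For $r=3$, with subscripts indicating the intervals,
\[
\Gamma_{23}\Gamma_{12}=\sum_{\sigma,\tau}2^{-|I_2|\,|\sigma^{-1}\tau|}\,|\tau_1\sigma_2\sigma_3)(\tau_1\tau_2\sigma_3| .
\]
The terms with $\sigma=\tau$ sum to $\Gamma$. Each rank one map in the sum has a unitary Choi matrix. By \eqref{e.sum}, the remaining terms therefore contribute at most $k!\,\eta$ to the norm of $J$. Both Choi matrices are supported on the range of $P$, so $(1-\eta)\Gamma\preceq\Gamma_{23}\Gamma_{12}\preceq(1+\eta)\Gamma$. The same holds for the opposite order. For larger $r$, the last brick can be moved to the beginning or to the end of the product. We conclude by induction, merging $I_1,\dots,I_{r-2}$ into one interval.
\end{proof}

The next lemma turns a one-sided bound with a large constant into a design.

\begin{lemma}\label{l.sandwich}
Let $D\ge2k^2$. Let $W,W',T$ be independent random unitaries on $\C^D$, with $W'$ distributed as $W$. Assume that $\Phi_W\preceq R\,\Gamma$ and $\|\Phi_T-\Pi\|_{2\to2}\le\lambda$. Then $W'TW$ is a $k$-design with relative error $2R\lambda$.
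\end{lemma}

\begin{proof}
Take a singular value decomposition $\Phi_T-\Pi=\sum_is_i|f_i)(g_i|$, where $(f_i)$ and $(g_i)$ are orthonormal bases and $0\le s_i\le\lambda$. Put $a_i=\Phi_Wf_i$ and $b_i=\Phi_W^\dagger g_i$. Since $\Phi_W\Pi\Phi_W=\Pi$,
\[
\mathcal E:=J(\Phi_{W'TW})-J(\Pi)=\sum_is_i\,a_i\otimes\bar b_i .
\]
Moreover,
\[
\sum_ia_i\otimes\bar a_i=J(\Phi_W\Phi_W^\dagger),\qquad \sum_ib_i\otimes\bar b_i=J(\Phi_W^\dagger\Phi_W).
\]
As $\Phi_W^\dagger=\Phi_{W^*}$, both are averages of unitary conjugates of $J(\Phi_W)$. Their norms are thus at most $R\,k!$.

We now repeat the proof of Haagerup's Cauchy--Schwarz inequality \cite{Haa}. Let $X,Y$ have Hilbert--Schmidt norm one. By the polar decomposition, $X=X_1X_2$ and $Y^*=Y_1Y_2$, where each factor has Schatten $4$-norm one. Then
\begin{align*}
|\bra Y\mathcal E\ket X|&=\Big|\sum_is_i\Tr\big[(Y_2a_iX_1)(X_2b_i^*Y_1)\big]\Big|\\
&\le\lambda\Big(\sum_i\|Y_2a_iX_1\|_{\rm HS}^2\Big)^{1/2}\Big(\sum_i\|Y_1^*b_iX_2^*\|_{\rm HS}^2\Big)^{1/2}.
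\end{align*}
The first sum equals $\bra{Y_2^*Y_2}\sum_ia_i\otimes\bar a_i\ket{X_1X_1^*}$, which is at most $R\,k!$. The second is bounded in the same way. Hence $\|\mathcal E\|\le\lambda R\,k!$. Finally, $\mathcal E$ is Hermitian and supported on the range of $P$, while $J(\Pi)\ge k!P/2$ by Lemma \ref{l.glue}(i).
\end{proof}

We will apply the lemma together with the following result. It is the case of the representation $U\mapsto U^{\otimes k}\otimes\bar U^{\otimes k}$ in \cite[Theorem 1.3]{BH}.

\begin{theorem}[Baer and Haah]\label{t.gap}
On a line of $m\ge2$ qubits, let $T$ apply independent Haar gates first to the pairs $(2j-1,2j)$ and then to the pairs $(2j,2j+1)$. For all $m$ and $k$,
\[
\|\Phi_T-\Pi\|_{2\to2}\le1-2^{-53}.
\]
\end{theorem}

\subsection{Self-averaging and the Gaussian bound}

In this section $D=2^\ell$, and $U,A,B,Q$ are as in \eqref{e.U} and \eqref{e.Q}.

\begin{proposition}\label{p.gauss}
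If $D\ge k^6$, then $\Phi_U\preceq e^2\,\Gamma$.
\end{proposition}

We first compare the martingale with a Gaussian one. Let $(\gamma_x)$ be independent standard complex Gaussians. For fixed vectors $v_x$, put $M=\sum_xz_xv_x$ and $M'=\sum_x\gamma_xv_x$. Then
\begin{equation}\label{e.mart}
\E\big[\proj M^{\otimes k}\big]\le\E\big[\proj{M'}^{\otimes k}\big]=k!\,P\Big(\sum_x\proj{v_x}\Big)^{\otimes k}P .
\end{equation}
Indeed, testing on a vector reduces the inequality to $\E|q(z)|^2\le\E|q(\gamma)|^2$ for a holomorphic polynomial $q$. Distinct monomials are orthogonal under both laws, and $\E|z^\alpha|^2=1\le\alpha!=\E|\gamma^\alpha|^2$. The equality in \eqref{e.mart} is the Wick theorem.

Taking $v_x=\ket x\otimes\ket x$ shows that $\Phi_Z\preceq\Phi_G$, where $Z$ is an ideal screen and $G=\mathrm{diag}(\gamma_x)$. For $\mathbf y,\mathbf y'\in(\F_2^\ell)^k$, the two maps act by
\begin{equation}\label{e.screens}
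\begin{aligned}
\Phi_Z(X)_{\mathbf y\mathbf y'}&=X_{\mathbf y\mathbf y'}\,\mathbf 1[\mathbf y'\text{ is a rearrangement of }\mathbf y],\\
\Phi_G(X)_{\mathbf y\mathbf y'}&=X_{\mathbf y\mathbf y'}\sum_{\tau\in S_k}\mathbf 1[\mathbf y=\tau\mathbf y'] .
\end{aligned}
\end{equation}
Let $\mathsf s(\mathbf x)$ be the number of permutations that fix the $k$-tuple $\mathbf x$.

\begin{lemma}\label{l.pair}
For every $\mathbf x\in(\F_2^\ell)^k$,
\[
\Phi_A(\proj{\mathbf x})\le e^{k^6/(2D)}\,\mathsf s(\mathbf x)\,D^{-k}.
\]
\end{lemma}

\begin{proof}
Write $\mathbf H=H^{\otimes k}$, and note that it commutes with permutations. Replacing the screens $Z_1$ and $Z_2$ by Gaussian ones gives
\[
\Phi_A(\proj{\mathbf x})\le Y:=\Phi_Z\Phi_H\Phi_G\Phi_H\Phi_G\Phi_H(\proj{\mathbf x}).
\]
By \eqref{e.screens}, the matrix $\Phi_G\Phi_H(\proj{\mathbf x})$ is $D^{-k}\sum_\sigma\sigma$, conjugated by the diagonal matrix with entries $(-1)^{\mathbf x\cdot\mathbf y}$. The Fourier transform turns this diagonal matrix into the translation by $\mathbf x$. So $\Phi_H\Phi_G\Phi_H(\proj{\mathbf x})$ has entries
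\[
D^{-k}\sum_\sigma\mathbf 1[\mathbf y+\mathbf x=\sigma(\mathbf y'+\mathbf x)] .
\]
Apply $\Phi_G$ again, and substitute $\nu=\sigma\tau^{-1}$. We obtain
\begin{equation}\label{e.Y}
Y=D^{-k}\sum_{\nu,\sigma}\Phi_Z\big(\mathbf H\,\mathbf 1_{E_{\nu,\sigma}}\mathbf H\,\nu^{-1}\sigma\big),\qquad
E_{\nu,\sigma}:=\{\mathbf y:\mathbf y+\nu\mathbf y=\mathbf x+\sigma\mathbf x\},
\end{equation}
where $\mathbf 1_E$ is the diagonal projection onto $E$. The terms with $\nu=\mathrm{id}$ are the ladder pairings, in which the two screens pair the copies in the same way.

Fix $\nu$. If $E_{\nu,\sigma}\ne\emptyset$, then $\sigma\mathbf x$ agrees with $\mathbf x$ at every index fixed by $\nu$. There are at most $k^{2|\nu|}$ such rearrangements of $\mathbf x$. Hence at most $\mathsf s(\mathbf x)k^{2|\nu|}$ permutations $\sigma$ contribute.

For such a $\sigma$, the set $E=E_{\nu,\sigma}$ is a coset of $\{\mathbf y:\nu\mathbf y=\mathbf y\}$, and has $D^{k-|\nu|}$ elements. The entry
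\[
(\mathbf H\mathbf 1_E\mathbf H)_{\mathbf y\mathbf w}=D^{-k}\sum_{\mathbf e\in E}(-1)^{\mathbf e\cdot(\mathbf y+\mathbf w)}
\]
has modulus at most $D^{-|\nu|}$. The oscillating phase makes it vanish unless $\mathbf w$ agrees with $\mathbf y$ at every index fixed by $\nu$. Multiplication by $\nu^{-1}\sigma$ replaces the column index by a rearrangement of it, and $\Phi_Z$ then keeps only those $\mathbf w$ that are rearrangements of $\mathbf y$. So each row of the corresponding term in \eqref{e.Y} has at most $k^{2|\nu|}$ nonzero entries.

Altogether, the absolute sum of each row of $Y$ is at most
\[
D^{-k}\,\mathsf s(\mathbf x)\sum_\nu(k^4/D)^{|\nu|}\le D^{-k}\,\mathsf s(\mathbf x)\,e^{k^6/(2D)},
\]
by \eqref{e.sum}. Since $Y$ is Hermitian, this bounds its norm.
\end{proof}

The mean of $Q$ is $1/D$ times the identity. The next lemma says that, as an upper bound, $Q$ may be replaced by its mean in moments of order $k$.

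\begin{lemma}\label{l.self}
We have $\E Q^{\otimes k}\le e^{2k^6/D}D^{-k}$.
\end{lemma}

\begin{proof}
The matrices $A$ and $B$ are independent and have the same law. By Lemma \ref{l.pair},
\[
\E Q^{\otimes k}=\sum_{\mathbf x}\Phi_A(\proj{\mathbf x})\otimes\Phi_A(\proj{\mathbf x})\le e^{k^6/D}D^{-2k}\sum_{\mathbf x}\mathsf s(\mathbf x)^2 .
\]
Write $\mathsf s(\mathbf x)=\prod_{i\le k}\#\{j\le i:x_j=x_i\}$, and draw $x_1,\dots,x_k$ independently and uniformly. Each factor is at most $k$. Given the previous draws, it differs from $1$ with probability at most $k/D$. Therefore $D^{-k}\sum_{\mathbf x}\mathsf s(\mathbf x)^2\le(1+k^3/D)^k\le e^{k^4/D}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.gauss}]
We have $\ket U=\sum_xz_x\,A\ket x\otimes B\ket x$, where $z_x$ are the entries of $Z_0$. Apply \eqref{e.mart} conditionally on $A$ and $B$, and then use \eqref{e.choi} and Lemma \ref{l.self}:
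\[
J(\Phi_U)\le D^kk!\,P\big(\E Q^{\otimes k}\big)P\le e^2k!\,P=e^2J(\Gamma).\qedhere
\]
\end{proof}

\subsection{From the Gaussian bound to a design}

An ideal screen has $D$ parameters, which is too many. The following proposition provides a substitute. It is proved in Section \ref{s.screen}.

\begin{proposition}\label{p.screen}
Let $6\log_2k\le\ell\le28\log_2k$, and let $Z$ be an ideal screen on $\ell$ qubits. There is a random diagonal unitary $\tilde Z$, given by a circuit of depth $\les k/\log k$ on these $\ell$ qubits, such that $\Phi_{\tilde Z}\preceq2\,\Phi_Z$.
\end{proposition}

Assuming it, we finish the proof of the theorem in three steps. Put $\ell_0=\lceil6\log_2k\rceil$. Then $\ell_0\le n$ and $4\ell_0\le28\log_2k$.

\subsubsection*{Short intervals}
Let $\ell_0\le\ell\le4\ell_0$. Replace the seven screens in \eqref{e.U} by independent copies of $\tilde Z$. By Propositions \ref{p.gauss} and \ref{p.screen}, we get a circuit $\tilde U$ on $\ell$ qubits, of depth $\les k/\log k$, with
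\begin{equation}\label{e.brick}
\Phi_{\tilde U}\preceq2^7e^2\,\Gamma\preceq1000\,\Gamma .
\end{equation}

\subsubsection*{Intermediate intervals}
Let $m\ge\ell_0$ and $0<\delta<1$. Divide $m$ qubits into intervals with lengths in $[\ell_0,2\ell_0)$. Let $W$ be the two-layer product of bricks satisfying \eqref{e.brick}. If there is only one interval, let $W=\tilde U$. By Lemma \ref{l.glue}(ii),
\[
\Phi_W\preceq2000^m\,\Gamma .
\]
Let $T$ be the product of $t$ independent copies of the circuit in Theorem \ref{t.gap}. Then $\|\Phi_T-\Pi\|_{2\to2}\le(1-2^{-53})^t$. By Lemma \ref{l.sandwich}, the circuit $W'TW$ has relative error at most $\delta$ for some $t\les m+\log(1/\delta)$. Thus
\begin{equation}\label{e.medium}
\mathsf d(m,k,\delta)\les\frac k{\log k}+m+\log\frac1\delta .
\end{equation}

\subsubsection*{The whole line}
Put $\delta=\eps/(20n)$ and $\xi=\lceil\log_2(k^6/\delta)\rceil$. Then
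\[
\ell_0\le\xi\les\frac k{\log k}+\log\frac n\eps .
\]
If $n<2\xi$, the bound \eqref{e.main} follows from \eqref{e.medium} with $m=n$. Otherwise, divide the line into $r\ge2$ intervals with lengths in $[\xi,2\xi)$. Form the two-layer product of the designs with error $\delta$ given by \eqref{e.medium}. Its depth satisfies \eqref{e.main}.

To estimate its error, apply Lemma \ref{l.glue} with $\eta=\delta$. We compare each brick first with a Haar unitary and then with a Gaussian matrix. Next we glue the Gaussian bricks, and finally we compare $\Gamma$ with $\Pi$ on the whole line. This makes at most $3n$ comparisons, each costing a factor between $e^{-2\delta}$ and $e^{2\delta}$. The moment map therefore lies between $e^{-6n\delta}\Pi$ and $e^{6n\delta}\Pi$, which implies \eqref{e.design}. The second assertion of the theorem follows from Proposition \ref{p.lower}. \qed

\subsection{Proof of Proposition \ref{p.screen}}\label{s.screen}

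If $k$ is bounded, then so is $\ell$, and we can take $\tilde Z=Z$. We assume from now on that $k$ exceeds a large absolute constant. Let $b$ be the largest even integer such that
\[
V:=2^b\le k^{1/20}.
\]
Then $b\asymp\ell\asymp\log k$. In particular, any fixed power of $\ell$ is $\les V^{1/2}$.

We call an operation on at most $\ell$ qubits \emph{elementary} if it is one of the following:
\begin{itemize}
\item an invertible affine map over $\F_2$, such as a permutation of the qubits;
\item the Fourier transform on a register, viewed as a cyclic group;
\item a one-qubit gate, or the cyclic increment of a register, controlled on prescribed values of other qubits.
\end{itemize}
Each of these is exactly a product of $\ell^{O(1)}$ one- and two-qubit gates, with no ancillas. For controlled gates this is \cite[Corollary 7.6]{Bar}, and an increment is a product of controlled NOT gates. After routing by swaps, an elementary operation has depth $\ell^{O(1)}$ on the line.

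\subsubsection{Diagonal unitaries}
We include a proof of the following result of \cite{YAZ}.

\begin{lemma}\label{l.diag}
Every diagonal unitary on $2h$ consecutive qubits is a circuit of depth $\les4^h/h$.
\end{lemma}

\begin{proof}
Write the basis states as $(c,t)\in\F_2^h\times\F_2^h$, and expand the phase as $\sum_{u,v}\theta_{u,v}(-1)^{u\cdot c+v\cdot t}$. The $2^h$ terms with $v=0$ can be applied one at a time, in total depth $2^hh^{O(1)}$.

The nonzero vectors $v$ are covered by $\lceil2^h/h\rceil$ bases of $\F_2^h$. To see this, take runs of $h$ consecutive powers of a generator of $\F_{2^h}^*$. It suffices to treat each basis $(v_i)_{i\in\Z_h}$ in depth $\les2^h$.

By a linear change of variables, of depth $h^{O(1)}$ and undone at the end, we may suppose that the qubit $t_i$ holds $v_i\cdot t$. We may also suppose that the pairs $(c_i,t_i)$ are placed on the line in the order $i=0,1,-1,2,-2,\dots$. Then $t_i$ and $c_{i+j}$ are at distance $\les j$, for $1\le j\le h$.

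The cyclic reflected Gray code visits all of $\F_2^h$ and flips its $j$-th coordinate at most $2^{h-j+1}$ times. At each such flip, add $c_{i+j}$ to $t_i$ for every $i$. These gates act on disjoint pairs. They split into $O(j)$ groups of gates spanning disjoint intervals, so they take depth $\les j^2$. During the cycle, $t_i$ takes each of the values $u\cdot c+v_i\cdot t$, and it returns to its initial value. A layer of one-qubit phases between consecutive flips applies all the terms with $v=v_i$ that have not been applied before. The total depth is $\les\sum_jj^22^{h-j}\les2^h$.
\end{proof}

\subsubsection{Tables with long entries}
By Lemma \ref{l.diag}, a table of $V^6$ phases costs depth $\les V^6/b$. We show that, at the same cost, the phase can be multiplied by an integer stored in another register.

\begin{lemma}\label{l.table}
Consider a register $a\in\{0,1\}^{6b}$ and a register $z\in\{0,\dots,V-1\}$. For any functions $\vartheta:\{0,1\}^{6b}\to\R$ and $s:\{0,1\}^{6b}\to\Z$, the maps
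\[
\mathsf W_\vartheta\ket{a,z}=e^{iz\vartheta(a)}\ket{a,z},\qquad
\mathsf T_s\ket{a,z}=\ket{a,\,z+s(a)\bmod V}
\]
are circuits of depth $\les V^6/b$.
\end{lemma}

\begin{proof}
The Fourier transform in $z$ conjugates $\mathsf T_s$ to $\mathsf W_{2\pi s/V}$, so it is enough to treat $\mathsf W_\vartheta$. Write $a=(u,v)$, where $u$ is a point of the affine plane $\F_V^2$ and $v\in\Z/V^4\Z$. Label the $V$ non-vertical directions of the plane by $j=0,\dots,V-1$. Let $L_j(u)$ be the line through $u$ in direction $j$, and for a line $L$ put $\vartheta(L,v)=\sum_{u'\in L}\vartheta(u',v)$. Each direction gives one way to recover $\vartheta(u,v)$, and therefore
\begin{equation}\label{e.lines}
z\,\vartheta(u,v)=\sum_{j<z}\Big[\vartheta(L_j(u),v)-\sum_{u'\in L_j(u)\setminus\{u\}}\vartheta(u',v)\Big].
\end{equation}
Distinct lines through $u$ meet only at $u$. Hence each of the $V^2$ non-vertical lines, and each of the $V^2$ points, occurs at most once on the right. We may thus rewrite \eqref{e.lines} as
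\[
z\,\vartheta(u,v)=\sum_{\kappa=1}^{2V^2}\chi_\kappa(u,z)\,\theta_\kappa(v),\qquad\chi_\kappa(u,z)\in\{0,1\}.
\]
It remains to apply one phase $e^{i\chi(u,z)\theta(v)}$ in depth $\les V^4/b$.

Let $\bar\theta$ be the mean of $\theta$. There is a real function $\varphi$ on $\Z/V^4\Z$ with $\theta(v)=\bar\theta+\varphi(v+1)-\varphi(v)$. Define
\[
\mathsf S\ket{u,z,v}=\ket{u,z,v+\chi(u,z)},\qquad \Delta\ket v=e^{i\varphi(v)}\ket v .
\]
Then $\Delta^{-1}\mathsf S^{-1}\Delta\mathsf S$ is diagonal, with phase $\chi(u,z)(\theta(v)-\bar\theta)$. The pair $(u,z)$ takes $V^3$ values. So both $\mathsf S$ and the missing factor $e^{i\chi(u,z)\bar\theta}$ are products of at most $V^3$ elementary operations. By Lemma \ref{l.diag} with $h=2b$, the operator $\Delta$ has depth $\les V^4/b$. Since $V^3\ell^{O(1)}\les V^4/b$, the proof is complete.
\end{proof}

\subsubsection{One round of random phases}
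Put $K=V^8$. We partition $\F_2^\ell$ into $K$ \emph{cells} according to the first $8b$ bits. For $\mu:\F_2^\ell\to\Z$ and $\phi:\F_2^\ell\to\R$, write $\mu\cdot\phi=\sum_w\mu(w)\phi(w)$.

\begin{lemma}\label{l.round}
There is a random diagonal unitary $\mathrm{diag}(e^{i\phi})$ on $\ell$ qubits, of depth $\les K/b$, with the following property. If $\mu:\F_2^\ell\to\Z$ has $|\supp\mu|\le2k$, and its support meets $N$ cells, then
\[
|\E e^{i\mu\cdot\phi}|\le V^{-N/3}.
\]
\end{lemma}

\begin{proof}
Split the qubits into registers $a,y,z,x$ of sizes $6b$, $b$, $b$ and $\ell-8b$. A cell is a value of $c=(a,y,z)$. We regard $x$ as an element of a cyclic group of order $2^{\ell-8b}>2k$. We also cut its bits into $r\le2\ell/b\les1$ digits $x_1,\dots,x_r$, each smaller than $\sqrt V$. Fix a prime $p\in(V/2,V)$. For $s\in\{1,\dots,p-1\}^r$ define
\[
g_s(x):=s_1^{x_1}\cdots s_r^{x_r}\bmod p\ \in\{1,\dots,p-1\}.
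\]
Choose $s(c)\in\{1,\dots,p-1\}^r$ and $\vartheta(c)\in[0,2\pi)$ uniformly, all independently, and set
\begin{equation}\label{e.phi}
\phi(c,x):=\vartheta(c)\big[g_{s(c)}(x+1)-g_{s(c)}(x)\big].
\end{equation}

\emph{The estimate.} The cells are independent, so it is enough to consider one cell $c$ that meets the support of $\mu$. Its contribution to $\mu\cdot\phi$ is
\[
\vartheta(c)\sum_x\mu'(x)g_{s(c)}(x),\qquad\mu'(x):=\mu(c,x-1)-\mu(c,x).
\]
The function $\mu(c,\cdot)$ is nonzero and vanishes somewhere, so $\mu'\ne0$. Averaging over $\vartheta(c)$, we see that the cell contributes the factor
\[
\mathbb P\Big(\sum_x\mu'(x)g_{s(c)}(x)=0\Big).
\]
Divide $\mu'$ by the greatest common divisor of its values, and reduce modulo $p$. The sum becomes a nonzero polynomial in $s(c)$ over $\F_p$, of total degree at most $r\sqrt V$. By the Schwartz--Zippel lemma, the probability is at most $r\sqrt V/(p-1)$. This is at most $V^{-1/3}$ for large $k$.

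\emph{The circuit.} We first apply the phase \eqref{e.phi} on the cells with $(y,z)=(0,1)$, and no phase on the others. Write $s(a)$ and $\vartheta(a)$ for the values at $c=(a,0,1)$.

For $j\le r$, let $\mathsf M_j$ replace $z$ by $zy^{x_j}\bmod p$ if $0<y<p$ and $z<p$, and do nothing otherwise. This is a permutation of the basis states of at most $5b/2$ qubits, hence a product of at most $V^{5/2}$ transpositions. A transposition is a controlled NOT gate conjugated by an affine map. So $\mathsf M_j$ has depth at most $V^{5/2}\ell^{O(1)}$.

Let $\mathsf T_j$ add $s_j(a)$ to the register $y$, as in Lemma \ref{l.table}, and put
\[
\mathsf R=\prod_{j=1}^r\mathsf T_j^{-1}\mathsf M_j\mathsf T_j,\qquad\Lambda=\mathsf R^{-1}\mathsf W_\vartheta\mathsf R .
\]
The operator $\mathsf R$ permutes the basis states, and maps $\ket{a,0,1,x}$ to $\ket{a,0,g_{s(a)}(x),x}$. Thus $\Lambda$ is diagonal, and its phase at $(a,0,1,x)$ is $\vartheta(a)g_{s(a)}(x)$.

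To remove the phase of $\Lambda$ on the other cells, let $\mathsf S$ increment $x$ if $(y,z)=(0,1)$, and do nothing otherwise. Then $\Lambda^{-1}\mathsf S^{-1}\Lambda\mathsf S$ has the phase \eqref{e.phi} where $(y,z)=(0,1)$, and phase zero elsewhere. By Lemma \ref{l.table}, and since $r\les1$, its depth is $\les V^6/b$.

After conjugation by NOT gates, the same circuit serves any other value of $(y,z)$. Running through all $V^2$ values gives $\mathrm{diag}(e^{i\phi})$ in depth $\les V^8/b$.
\end{proof}

\subsubsection{Spreading the support over the cells}
For an invertible linear map $L$ of $\F_2^\ell$, let $\pi_L(w)$ be the cell containing $Lw$.

\begin{lemma}\label{l.hash}
Let $m=3K\ell$. There are invertible linear maps $L_1,\dots,L_m$ such that every $S\subset\F_2^\ell$ with $|S|\le2k$ satisfies
\[
\frac1m\sum_{j=1}^m|\pi_{L_j}(S)|\ge\frac{K|S|}{6k}.
\]
\end{lemma}

\begin{proof}
Choose the maps independently and uniformly. For $w\ne0$, the event $\pi_{L_j}(w)=0$ has probability at most $1/K$. By the Chernoff bound, it occurs for more than $2m/K$ indices $j$ with probability at most $e^{-m/(3K)}=e^{-\ell}$. There are fewer than $2^\ell$ vectors $w\neq0$, so we can fix maps for which this happens for none of them.

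Let $S\neq\emptyset$, and let $N_j$ count the ordered pairs of points of $S$ with the same image under $\pi_{L_j}$. The average of $N_j$ over $j$ is at most $|S|+2|S|^2/K$. By the Cauchy--Schwarz inequality, $|\pi_{L_j}(S)|\ge|S|^2/N_j$. By convexity, the average of $|\pi_{L_j}(S)|$ is therefore at least
\[
\Big(\frac1{|S|}+\frac2K\Big)^{-1}\ge\frac{\min(|S|,K)}3 .
\]
Since $K\le k$ and $|S|\le2k$, we have $\min(|S|,K)\ge K|S|/(2k)$.
\end{proof}

\subsubsection{End of the proof}
Recall that $D=2^\ell\le k^{28}$. Fix an absolute constant $C_0$ such that $V^{C_0/18}\ge4kD$, and put $\rho=\lceil C_0k/(Km)\rceil$. Take independent copies $\phi_{j,t}$ of the phase in Lemma \ref{l.round}, and define
\[
\tilde\phi(w):=\sum_{j=1}^m\sum_{t=1}^{\rho}\phi_{j,t}(L_jw),\qquad\tilde Z:=\mathrm{diag}(e^{i\tilde\phi}).
\]
Conjugation by $L_j$ is elementary. Since $Km=3V^{16}\ell\le k$ for large $k$, the depth of $\tilde Z$ is
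\[
\les\rho m\,\frac Kb\le\frac{C_0k+Km}{b}\les\frac k{\log k}.
\]

Let $\mu$ be integer valued, with support $S$ and $|S|\le2k$. By Lemma \ref{l.hash}, the numbers of cells met in the $\rho m$ rounds add up to at least $C_0|S|/6$. Lemma \ref{l.round} then gives
\begin{equation}\label{e.bias}
|\E e^{i\mu\cdot\tilde\phi}|\le V^{-C_0|S|/18}\le(4kD)^{-|S|}.
\end{equation}

Fix a vector $\zeta\in(\C^D\otimes\C^D)^{\otimes k}$, and consider the function
\[
f(\phi):=\big|\big\langle\zeta,\ket{\mathrm{diag}(e^{i\phi})}^{\otimes k}\big\rangle\big|^2=\sum_\mu\hat f(\mu)e^{i\mu\cdot\phi}.
\]
This is a nonnegative trigonometric polynomial, so $|\hat f(\mu)|\le\hat f(0)$. Its frequencies satisfy $|\supp\mu|\le2k$ and $\max|\mu|\le k$. At most $(2kD)^j$ of them have a support of size $j$. By \eqref{e.bias},
\[
\E f(\tilde\phi)\le\hat f(0)\sum_{j\ge0}(2kD)^j(4kD)^{-j}=2\hat f(0).
\]
The coefficient $\hat f(0)$ is the mean of $f$ for an ideal screen. In view of \eqref{e.choi}, we have shown that $J(\Phi_{\tilde Z})\le2J(\Phi_Z)$. This proves Proposition \ref{p.screen}, and with it Theorem \ref{t.main}. \qed

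\section{Proof of the result from Section \ref{s.scope}}\label{s.cor}

In Corollary \ref{c.size} we have $\log n\le a^{-1}\log k\les a^{-1}k/\log k$. So Theorem \ref{t.main} gives a design on the line with depth $O_{a,\eps}(k/\log k)$, and hence with $O_{a,\eps}(nk/\log k)$ gates.

Conversely, suppose that every circuit of a design has at most $N$ gates, placed on arbitrary pairs of qubits. After padding with identities, there are at most $n^{2N}$ possible placements. Applying the argument of Section \ref{s.rank} to each of them, we get
\[
\operatorname{rank}\rho_U\le\big(n^2(k+1)^{15}\big)^N .
\]
Together with \eqref{e.rank}, this gives $N\gtrsim nk/\log(nk)$, and $\log(nk)\le(1+1/a)\log k$. A layer contains at most $n$ gates, so the bound on the depth follows. \qed

\end{document}
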